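\documentclass[aps,prl,onecolumn,notitlepage]{revtex4-1}

\usepackage{amssymb,amsmath}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\nsum}{\sum\nolimits^{(n)}}

\begin{document}

\title{Spherical and Ising spin glasses at criticality: replica solution to all orders beyond mean-field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We derive the replicated partition function of the infinite-range spherical spin glass throughout its critical window, to all orders in the number of spins $N$. For every complex replica number $n$ with ${\rm Re}\,n<2$, the $n$th moment of the normalized partition function is $N^{n(n-1)/12}$ times an asymptotic series in $N^{-1/3}$ with coefficients analytic in $n$. The threshold $2$ is sharp. The proof is rigorous and rests on a recursion in $N$, with no ansatz for the overlap matrix. The limit $n\to0$ gives complete expansions of the quenched free energy, of all its cumulants and of all overlap moments. The same results hold for the Ising Sherrington-Kirkpatrick model, and the two partition functions have the same leading coefficient.
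\end{abstract}

\maketitle

Infinite-range spin glasses are the standard testing ground for the theory of phase transitions with quenched disorder \cite{EA,SK}. Their thermodynamic limit is governed by a saddle point. At the transition temperature that saddle point is degenerate and the loop expansion breaks down. The passage of a large sample from the paramagnet to the glass is then controlled by fluctuations that mean-field theory leaves out.

The simplest such system is the spherical model of Kosterlitz, Thouless and Jones (KTJ) \cite{KTJ}. Akhanjee and Rudnick \cite{AR} proposed to treat it beyond mean-field theory, and without an ansatz in replica space, by mapping $n$ replicas onto a Coulomb gas described by a Painlev\'e IV $\tau$ function. They recover the KTJ thermodynamics, after replacing the orthogonal ensemble by the unitary one and extrapolating from integer $n$, and they leave Ising spins as a goal. Rigorous work has since found the limit law of the spherical free energy away from the transition \cite{BL} and near it \cite{Landon,JKOP}.

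For the Ising Sherrington-Kirkpatrick (SK) model, critical finite-size corrections were predicted by Parisi, Ritort and Slanina from a cubic replica action \cite{PRS}, and the variance of the free energy by Aspelmeier \cite{Asp}. Following near-critical work of Dey and Kang \cite{DK}, Du and Huang proved that at the critical point $\ln Z$ has variance $\frac16\ln N+O(1)$ and obeys a central limit theorem \cite{DH}. They also identified the limiting overlap law \cite{DH2}. Cheng, Liu, Shao and Xu extended the limit theorem across the transition \cite{CLSX}, and a proof that the variance has a constant term is announced in Ref.~\cite{Tierz}. For both models, these limit theorems resolve $\ln Z$ up to $o(\sqrt{\ln N})$. They do not give the replica moments at non-integer $n$.

In this letter we obtain those moments to all orders in $N^{-1/3}$, for complex $n$ with ${\rm Re}\,n<2$. In particular the quenched average of $\ln Z$ is expanded up to an arbitrary inverse power of $N$. We keep the couplings real and impose the spherical constraint exactly in every replica. In place of the recursion in $n$ used in Ref.~\cite{AR}, we derive a recursion in $N$ by the cavity method \cite{Tal,ASS}: one spin is added while the temperature is moved so as to stay at the same point of the critical window. At leading order this step multiplies all overlap correlations by the same factor. As a result, crude power-law bounds improve themselves into a full asymptotic series. The argument treats spherical and Ising spins together.

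The coupling matrix $M$ is real, symmetric and $N\times N$, with independent centered Gaussian entries of variance $1/N$ above the diagonal and $2/N$ on it. A configuration is a unit vector $x\in\mathbb R^N$. The probability measure $\mu$ is uniform on the unit sphere for the spherical model and on $\{\pm N^{-1/2}\}^N$ for the Ising model. With $\E$ the disorder average, we set
\begin{equation}
H_N(x)=\frac{\beta N}{2}\,x^TMx,\qquad Z=\int e^{H_N}d\mu,\qquad L=\frac{Z}{\E Z}=Ze^{-N\beta^2/4}.
\label{eq:model}
\end{equation}
(For Ising spins the diagonal of $M$ only adds to $\ln Z$ an independent centered Gaussian of variance $\beta^2/2$.) Brackets $\langle\cdot\rangle$ denote the Gibbs average over independent replicas $x^1,x^2,\dots$, whose overlaps are $R_{ab}=x^a\cdot x^b$. The critical window is parametrized by a real number $\tau$:
\begin{equation}
h=N^{-1/3},\qquad \beta^2=1+\tau h,\qquad X_{ab}=R_{ab}/h .
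\end{equation}
In these variables
\begin{equation}
\E\,H_N(x^a)H_N(x^b)=\tfrac12\beta^2NR_{ab}^2=\tfrac12(h^{-1}+\tau)X_{ab}^2 .
\label{eq:cov}
\end{equation}
Let $P$ be any polynomial in finitely many $X_{ab}$ with $a<b$. Our main result is that, in both models and for every $K\ge1$,
\begin{equation}
m_N(P)\equiv\E\big[L^n\langle P\rangle\big]=N^{\kappa}\Big[\sum_{j=0}^{K-1}\omega_j(P)\,N^{-j/3}+O(N^{-K/3})\Big],\qquad \kappa=\frac{n(n-1)}{12},
\label{eq:main}
\end{equation}
uniformly for $(n,\tau)$ in compact subsets of $\{{\rm Re}\,n<2\}\times\mathbb R$. The coefficients are analytic in $n$ and smooth in $\tau$, and the expansion may be differentiated any number of times in both. Writing $\Psi_j(n,\tau)=\omega_j(1)$, we also show that (i) $\Psi_0>0$ for real $n<2$, (ii) $\Psi_0$ is the same in the two models, and (iii) $\E L^n$ grows exponentially in $N$ for every real $n>2$.

From now on $(n,\tau)$ ranges over a fixed compact set and $N$ is large. Positive constants $c,C$ may depend on that set and change from line to line. A quantity is \emph{negligible} if it is smaller than every power of $N$. Let $\lambda(\cdot)$ be the largest eigenvalue, $\hat e$ a fixed unit vector and $\Phi$ the standard normal distribution function. Besides textbook tools, the proof of Eq.~(\ref{eq:main}) uses three published facts.
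\begin{itemize}
\item[(A)] $\Prob\{\lambda(M)\ge2+u\}\le Ce^{-cNu^{3/2}}$ for $0<u\le1$ \cite{LR}.
\item[(B)] For fixed real $t$, the variable $N^{2/3}[\lambda(M+(1+th)\hat e\hat e^T)-2]$ converges in law \cite{BV}.
\item[(C)] If $f$ is a convex function of a Gaussian vector, then $t\mapsto\Phi^{-1}(\Prob\{f\le t\})$ is concave. This is Ehrhard's inequality \cite{Ehr} for the sublevel sets of $f$.
\end{itemize}

Before deriving the recursion, we establish the crude bound on which it will act. For real $p$ in a compact subset of $(-\infty,2)$ and all $r\ge0$, we claim that
\begin{equation}
\E[L^p\pi_r]\le N^Ce^{-cr^3},\qquad \pi_r\equiv\langle\one\{|X_{12}|\ge r\}\rangle .
\label{eq:apriori}
\end{equation}
The link between critical overlaps and a spiked matrix is taken from Ref.~\cite{DH}, and a related cubic bound appears in Ref.~\cite{CLSX}. We start from the estimate
\begin{equation}
\Prob\{\lambda(M+\theta\hat e\hat e^T)\le2+\delta^2/4\}\le Ce^{-cN\delta^3},\qquad 0<\delta\le1,\quad\theta\ge1+\delta,
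\label{eq:spike}
\end{equation}
which follows from a test vector in the manner of Ref.~\cite{LR}. We may assume that $\theta=1+\delta$ and that $N\delta^3$ is large. Householder reduction starting from $\hat e$ makes $M$ tridiagonal with independent entries \cite{DE}. These are $\sqrt{2/N}\,g_k$ on the diagonal, with $g_k$ standard normal, and $\chi_{N-k}/\sqrt N$ next to it, with $\chi_m$ the length of a standard Gaussian vector in $\mathbb R^m$. The spike adds $\theta$ to the first diagonal entry. Put $z=\theta^{-2}$, so that $\delta/2\le1-z\le2\delta$. The vector with entries $(1-z)^{1/2}\theta^{1-k}$ has norm at most one, and its quadratic form is
\begin{equation}
Y=(1-z)\Big[\theta+\sum_{k\ge1}z^{k-1}\Big(\sqrt{\frac2N}\,g_k+\frac{2\chi_{N-k}}{\theta\sqrt N}\Big)\Big],
\end{equation}
where entries beyond the matrix are zero. Since $\E\chi_m\ge\sqrt{m-1}$ for $m\ge1$, we have $\E\chi_{N-k}/\sqrt N\ge1-(k+1)/N$ for all $k$. Hence $\E Y\ge\theta+\theta^{-1}-C/(N\delta)\ge2+3\delta^2/8$. As a function of the underlying standard Gaussians, $Y$ has Lipschitz constant at most $C\sqrt{\delta/N}$. The event in Eq.~(\ref{eq:spike}) forces $Y\le2+\delta^2/4$, so Gaussian concentration proves the estimate.

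Next consider two configurations $x,y$ with overlap $R=hX$. Completing the square gives, for bounded $f$,
\begin{equation}
\E\big[e^{H_N(x)+H_N(y)-N\beta^2/2}f(M)\big]=e^{NR^2/2+\tau X^2/2}\,\E f(M+\beta xx^T+\beta yy^T).
\label{eq:shift}
\end{equation}
In both models the even moments of $R$ under $\mu^{\otimes2}$ are at most those of a Gaussian of variance $1/N$. Therefore $\mu^{\otimes2}\{|R|\ge q\}\le2e^{-Nq^2/2}$, and integration over $0\le q\le1$ yields $\int e^{NR^2/2}d\mu^{\otimes2}\le1+N$. The perturbation in Eq.~(\ref{eq:shift}) dominates a rank-one spike of strength $\beta(1+|R|)$. This strength is at least $1+|R|/2$ once $|X|$ exceeds a large constant $r_0$. Let $A_r$ be the event $\lambda(M)\le2+r^2h^2/16$. Using Eq.~(\ref{eq:spike}) with $\delta=|R|/2$, and fact (A), we find for $r_0\le r\le N^{1/3}$ that
\begin{equation}
\E[L^2\pi_r;A_r]\le CNe^{-cr^3},\qquad \Prob(A_r^c)\le Ce^{-cr^3}.
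\label{eq:trunc}
\end{equation}
Here $r_0$ is chosen so that the cubic exponent absorbs $\tau X^2/2$. Taking $f=1$ instead gives, for all $r\ge0$,
\begin{equation}
\E[L^2(1-\pi_r)]\le2Ne^{Cr^2}.
\label{eq:small}
\end{equation}

Negative moments are controlled by Gaussian convexity, an idea used in Refs.~\cite{PV,Chen,Sch}. The one-replica version of Eq.~(\ref{eq:shift}) reads $\E[L;A_r]=\Prob\{\lambda(M+\beta\hat e\hat e^T)\le2+r^2h^2/16\}$. By fact (B) and monotonicity in $\beta$, this is at least $1/2$ for a large fixed $r$. For the same $r$, Eqs.~(\ref{eq:trunc}) and (\ref{eq:small}) give $\E[L^2;A_r]\le CN$. The Paley-Zygmund inequality then gives $\Prob\{L>1/4\}\ge c/N$, while Markov's inequality gives $\Prob\{L>N^8\}\le N^{-8}$. Thus the function $g(t)=\Phi^{-1}(\Prob\{\ln L\le t\})$ satisfies $g(-\ln4)\le2\sqrt{\ln N}$ and $g(8\ln N)\ge3\sqrt{\ln N}$. It is concave by fact (C), because $\ln L$ is convex in $M$. Its slope to the left of $-\ln4$ is therefore at least $1/(9\sqrt{\ln N})$, and
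\begin{equation}
\Prob\{4L\le e^{-u}\}\le e^{-cu^2/\ln N}\qquad(u\ge36\ln N).
\end{equation}
Integration shows that $\E L^p\le N^{C(p)}$ for every $p\le0$. By the Cauchy-Schwarz inequality,
\begin{equation}
\E\pi_r\le\Prob(A_r^c)+\big(\E[L^2\pi_r;A_r]\;\E L^{-2}\big)^{1/2}\le N^Ce^{-cr^3}.
\label{eq:tail}
\end{equation}
The final bound holds trivially for $r<r_0$ and for $r>N^{1/3}$ as well.

For $0<p<2$, let $r_*$ be the least positive integer $r$ with $\pi_r\le1/2$. Equation (\ref{eq:small}) gives $\E[L^2;r_*=r]\le4Ne^{Cr^2}$, and Eq.~(\ref{eq:tail}) gives $\Prob\{r_*=r\}\le N^Ce^{-c(r-1)^3}$. By H\"older's inequality,
\begin{equation}
\E L^p\le\sum_{r\ge1}\big(4Ne^{Cr^2}\big)^{p/2}\big(N^Ce^{-c(r-1)^3}\big)^{1-p/2}\le N^{C(p)} .
\end{equation}
All moments of order below $2$ are now polynomially bounded. One more application of H\"older's inequality, with Eq.~(\ref{eq:tail}), proves Eq.~(\ref{eq:apriori}). In particular
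\begin{equation}
\E\big[|L^n|\,\langle|P|\rangle\big]\le C_PN^{C_0},
\label{eq:crude}
\end{equation}
with an exponent $C_0$ that does not depend on $P$. Its value will play no role.

We now turn to the recursion, beginning with the meaning of a replica sum at complex $n$. If $F$ depends on $k$ replicas and $G$ is a symmetric function of two, define
\begin{equation}
F\nsum G=F\Big[\sum_{a<b\le k}G_{ab}+(n-k)\sum_{a\le k}G_{a,k+1}+\frac{(n-k)(n-k-1)}{2}\,G_{k+1,k+2}\Big].
\label{eq:nsum}
\end{equation}
Powers $F(\nsum G)^j$ are defined by iteration. Let $H_s=\sqrt s\,H^{(1)}+\sqrt{1-s}\,H^{(0)}$ interpolate between independent centered Gaussian Hamiltonians, and let $\Delta$ be the covariance of $H^{(1)}$ minus that of $H^{(0)}$. Let $L_s$ and $\langle\cdot\rangle_s$ be the partition function and Gibbs average for the weight $\exp(H_s-\frac12{\rm Var}H_s)$. Gaussian integration by parts gives
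\begin{equation}
\frac{d}{ds}\nu^n_s(F)=\nu^n_s\Big(F\nsum\Delta\Big),\qquad \nu_s^n(F)\equiv\E[L_s^n\langle F\rangle_s].
\label{eq:ibp}
\end{equation}
Indeed, $L_s^n\langle F\rangle_s$ is $L_s^{n-k}$ times an integral of $k$ weights. The two Gaussian derivatives fall on two different weights, on one weight and $L_s^{n-k}$, or both on $L_s^{n-k}$, and these are the three terms of Eq.~(\ref{eq:nsum}). The subtraction of $\frac12{\rm Var}H_s$ cancels the terms in which one weight is differentiated twice.

We identify monomials that differ by a relabeling of replicas, since their averages agree. For large integer $n$, the expression $F(\nsum G)^j$ is then just $F(\sum_{a<b\le n}G_{ab})^j$. The coefficient of each class of monomials is a polynomial in $n$. Hence an algebraic identity between such expressions holds for all complex $n$ once it holds for all large integers. Only these polynomials, and never the moments, will be continued from integer $n$.

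Write a configuration of $N+1$ spins as
\begin{equation}
x'=\Big(\sqrt{1-\ve^2/(N+1)}\;x,\ \ \ve/\sqrt{N+1}\Big).
\end{equation}
Under the uniform measure, $x$ is a uniform configuration of $N$ spins and $\ve$ is an independent symmetric variable, whose average we denote by $\E_\ve$. For Ising spins $\ve=\pm1$. On the sphere
\begin{equation}
\E_\ve\,\ve^{2l}=(2l-1)!!\prod_{i=0}^{l-1}\frac{N+1}{N+1+2i}.
\label{eq:epsmom}
\end{equation}
In both cases $\E_\ve\ve^2=1$. We give the larger system the same $\tau$ and mark its variables by primes. With $h'=h(1+h^3)^{-1/3}$ and $\eta_{ab}=\ve_a\ve_b$, its overlaps and the difference of covariances are
\begin{equation}
\begin{aligned}
X'_{ab}&=\frac{h}{h'}\sqrt{(1-h'^3\ve_a^2)(1-h'^3\ve_b^2)}\;X_{ab}+h'^2\eta_{ab},\\
\Delta_{ab}&=\tfrac12(h'^{-1}+\tau)X_{ab}'^2-\tfrac12(h^{-1}+\tau)X_{ab}^2 .
\end{aligned}
\label{eq:exact}
\end{equation}
Let $F$ be a function of a fixed number of replicas of $x'$, bounded by a power of $N$. We claim that, for each $K$ and all sufficiently large $J$,
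\begin{equation}
\E\big[L'^n\langle F\rangle'\big]=\sum_{j<J}\frac1{j!}\,\E\Big[L^n\Big\langle\widetilde\E_\ve\,F\Big(\nsum\Delta\Big)^j\Big\rangle\Big]+O(h^K),
\label{eq:cavity}
\end{equation}
where $\widetilde\E_\ve$ averages over independent $\ve_a$ conditioned on $|\ve_a|\le N^{1/10}$.

To prove this, interpolate between $H^{(0)}=H_N(x)$ and $H^{(1)}=H_{N+1}(x')$, with $\ve$ so conditioned. Then $|R'_{ab}-R_{ab}|\le2N^{-4/5}$. Since $\beta'^2(N+1)-\beta^2N$ is bounded,
\begin{equation}
|\Delta_{ab}|\le CN^{-1/20}+CN^{1/5}I_{ab},\qquad I_{ab}=\one\{|R_{ab}|>N^{-1/4}\}.
\label{eq:delta}
\end{equation}
For real $p<2$, Eq.~(\ref{eq:ibp}) gives $|\partial_s\nu^p_s(I_{12})|\le CN^{1/5}\nu_s^p(I_{12})$. Equation (\ref{eq:apriori}) gives $\nu_0^p(I_{12})\le N^Ce^{-cN^{1/4}}$. Thus $\nu_s^p(I_{12})$ is negligible, uniformly in $s\in[0,1]$. It follows that $|\partial_s\nu_s^p(1)|\le C\nu_s^p(1)$ up to a negligible term, and so $\nu_s^p(1)\le N^C$. Iterating Eq.~(\ref{eq:ibp}) and using H\"older's inequality with $p={\rm Re}\,n$, we obtain
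\begin{equation}
|\partial_s^J\nu_s^n(F)|\le C_J\|F\|_\infty\,\nu_s^p(|\Delta_{12}|^J)\le C_J'\|F\|_\infty N^{C-J/20},
\end{equation}
with $C$ independent of $J$. At $s=0$ the $\ve_a$ decouple from the $N$-spin system. Taylor's formula in $s$ therefore shows that $\nu_1^n(F)$ equals the right side of Eq.~(\ref{eq:cavity}).

It remains to remove the conditioning at $s=1$, which matters only on the sphere. Let $\zeta=\langle\one\{|\ve|>N^{1/10}\}\rangle'$. By rotation invariance of the disorder, $\bar\zeta=\E\zeta$ is the uniform measure of this set, so $\bar\zeta\le2\exp(-N^{1/5}/2)$. Also $L_1=L'(1-\zeta)/(1-\bar\zeta)$. On the event $\zeta\le\bar\zeta^{1/2}$, the quantities $L_1^n\langle F\rangle_1$ and $L'^n\langle F\rangle'$ differ by a negligible multiple of $|L'^n|$. The complementary event has probability at most $\bar\zeta^{1/2}$. Its contribution is negligible by H\"older's inequality, because all moments of $L_1$ and $L'$ of order below $2$ are polynomially bounded. This proves Eq.~(\ref{eq:cavity}).

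The essential step is the choice of $F$. The $N+1$ sites are equivalent after the disorder average. Therefore $\eta_{ab}=(N+1)x'^a_{N+1}x'^b_{N+1}$ can be replaced by $R'_{ab}=h'X'_{ab}$ whenever it multiplies a function of the overlaps $X'$. Consequently
\begin{equation}
\E\big[L'^n\langle U\rangle'\big]=0,\qquad U\equiv P(X')\nsum(\eta-h'X')X' .
\label{eq:U}
\end{equation}
We apply Eq.~(\ref{eq:cavity}) to $F=P(X')-\frac h3U$, for which the left side is $m_{N+1}(P)$.

On the right side we expand in $h$ at fixed $X$ and $\ve$. Since $h^3\ve_a^2\le1/2$, every $h$-derivative of the functions in Eq.~(\ref{eq:exact}) is bounded on $[0,h]$ by a polynomial in $|X|$ and $|\ve|$. The conditioned moments of $\ve$ differ negligibly from the unconditioned ones, which have expansions in $h^3$ by Eq.~(\ref{eq:epsmom}). Equation (\ref{eq:crude}) bounds all the remainders, and we arrive at
\begin{equation}
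m_{N+1}(P)=\sum_{j<K}h^j\,m_N(T_jP)+O(N^{C_0}h^K).
\label{eq:rec}
\end{equation}
Here $T_jP$ is the coefficient of $h^j$ in the formal series $\E_\ve[Fe^D]$, with $D=\nsum\Delta$. It is a polynomial in the overlaps, in $n$ and in $\tau$. It does not depend on $J\ge K$, because $\Delta$ vanishes at $h=0$.

We compute the first four coefficients, taking $n$ to be a large integer as explained above. With $w_{ab}=(\ve_a^2+\ve_b^2)/2$ and replica indices suppressed, Eq.~(\ref{eq:exact}) gives
\begin{equation}
\begin{aligned}
X'&=X+h^2\eta+h^3(\tfrac13-w)X-\tfrac23h^5\eta+O(h^6),\\
\Delta&=h\,\eta X+h^2\big[(\tfrac12-w)X^2+\tau\eta X\big]+h^3\big[\tfrac12\eta^2+\tau(\tfrac13-w)X^2\big]
+h^4\big[\tfrac\tau2\eta^2-w\eta X\big]+O(h^5).
\end{aligned}
\label{eq:taylor}
\end{equation}
Write $D=\sum_jh^jD_j$ and introduce
\begin{equation}
d=\frac{n(n-1)}2,\qquad S_2=\sum_{a<b}X_{ab}^2,\qquad S_3=\sum_{a<b<c}X_{ab}X_{bc}X_{ac},\qquad X\!\cdot\!\partial=\sum_{a<b}X_{ab}\frac{\partial}{\partial X_{ab}} .
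\end{equation}
A monomial in the $\ve_a$ has zero average unless every $\ve_a$ appears to an even power. Using only this and $\E_\ve\ve^2=1$, we find
\begin{equation}
\begin{gathered}
\E_\ve D_1=0,\qquad \E_\ve D_1^2=S_2,\qquad \E_\ve D_1^3=6S_3,\qquad \E_\ve D_2=-\tfrac12S_2,\\
\E_\ve D_1D_2=\tau S_2,\qquad \E_\ve D_3=\tfrac12d-\tfrac23\tau S_2,\qquad \E_\ve[D_1\,\eta\!\cdot\!\partial P]=X\!\cdot\!\partial P .
\end{gathered}
\end{equation}
The two parts of $F$ expand as
\begin{equation}
\begin{aligned}
P(X')&=P+h^2\,\eta\!\cdot\!\partial P+h^3\sum_{a<b}(\tfrac13-w_{ab})X_{ab}\frac{\partial P}{\partial X_{ab}}+O(h^4),\\
U&=\Big(D_1-hS_2+h^2\sum_{a<b}\eta_{ab}^2\Big)P+h^2D_1\,\eta\!\cdot\!\partial P+O(h^3).
\end{aligned}
\end{equation}
Multiplying by $e^D=1+hD_1+h^2(D_2+\frac12D_1^2)+h^3(D_3+D_1D_2+\frac16D_1^3)+\cdots$ and averaging yields
\begin{align}
\E_\ve[P(X')e^D]&=P+h^3\big(\tfrac12d+\tfrac13\tau S_2+S_3+\tfrac13X\!\cdot\!\partial\big)P+O(h^4),\label{eq:first}\\
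\E_\ve[Ue^D]&=h^2\big(d+\tau S_2+3S_3+X\!\cdot\!\partial\big)P+O(h^3).\label{eq:second}
\end{align}
When $h/3$ times the second line is subtracted from the first, the terms $S_2$, $S_3$ and $X\cdot\partial$ all cancel. What remains at order $h^3$ is the number $d/2-d/3=\kappa$. Hence, for every $P$ and every complex $n$,
\begin{equation}
T_0P=P,\qquad T_1P=T_2P=0,\qquad T_3P=\kappa P .
\label{eq:T}
\end{equation}

The recursion can now be solved. Put $u_N(P)=N^{-\kappa}m_N(P)$ and define $V_j$ by $\sum_jh^jV_j=(1+h^3)^{-\kappa}\sum_jh^jT_j$. Equation (\ref{eq:T}) says that $V_1=V_2=V_3=0$ and $V_4=T_4$. Therefore
\begin{equation}
u_{N+1}(P)-u_N(P)=\sum_{j=4}^{K-1}N^{-j/3}u_N(V_jP)+O(N^{C_1-K/3}),
\label{eq:flow}
\end{equation}
where $C_1=C_0+\max|\kappa|$ depends on neither $P$ nor $K$. The remainder can thus be made smaller than any given power of $N$.

Suppose that $u_N(P)=O(N^\alpha)$ for all $P$, with some $\alpha>0$. The increments in Eq.~(\ref{eq:flow}) are then $O(N^{\alpha-4/3})$. Summing them replaces $\alpha$ by $\alpha-1/3$ if $\alpha>1/3$, and by $0$ if $\alpha<1/3$. By Eq.~(\ref{eq:crude}) we may start from any $\alpha\ge C_1$ that is not a multiple of $1/3$. After finitely many steps we conclude that every $u_N(P)$ is bounded. The increments are then $O(N^{-4/3})$, so $u_N(P)$ has a limit $\omega_0(P)$ and differs from it by $O(N^{-1/3})$.

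Assume next that Eq.~(\ref{eq:main}) holds for all $P$ with $K=l$. Substituting it into Eq.~(\ref{eq:flow}) gives
\begin{equation}
u_{N+1}(P)-u_N(P)=\sum_{j=4}^{l+3}a_j(P)N^{-j/3}+O(N^{-(l+4)/3}),\qquad a_j(P)=\sum_{i=4}^{j}\omega_{j-i}(V_iP).
\end{equation}
Summing from $N$ to infinity with the Euler-Maclaurin formula gives Eq.~(\ref{eq:main}) with $K=l+1$. This completes the induction. It also shows that each $\omega_j(P)$ is $\omega_0$ applied to a polynomial computable by finite algebra. For example,
\begin{equation}
\omega_1(P)=-3\,\omega_0(T_4P).
\label{eq:omega1}
\end{equation}
All estimates are locally uniform and $u_N(P)$ is entire in $n$. The coefficients are therefore analytic, and Cauchy's formula permits differentiation in $n$. By Eq.~(\ref{eq:cov}) and Gaussian integration by parts, $\partial_\tau m_N(P)=\frac12m_N(P\nsum X^2)$. The right side has an expansion of its own, and integrating that expansion justifies termwise differentiation in $\tau$.

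For property (i), let $n<2$ be real. Then $m_N(1)\ge N^{-C}$: Jensen's inequality gives $\E L^n\ge1$ outside $0<n<1$, and $\E L^n\ge1/\E L^{-n}$ inside. Equation (\ref{eq:apriori}) with $r=\ln N$ now gives $|m_N(P)|\le C_P(\ln N)^{\deg P}m_N(1)$. By Eq.~(\ref{eq:flow}), $u_{N+1}(1)/u_N(1)=1+O(N^{-5/4})$. The product of these positive ratios converges to a positive limit, so $\Psi_0>0$.

For property (ii) we adapt the sphere-to-cube comparison of Ref.~\cite{DH}. Build the spherical and Ising variables $L_{\rm S}$ and $L_{\rm I}$ from the same $M$, and let $\E_O$ average over its Haar-distributed eigenvectors at fixed spectrum. Then $\E_OL_{\rm I}=L_{\rm S}$. Moreover $\E_OL_{\rm I}^2$ and $L_{\rm S}^2$ are the averages of the same function $\Gamma(R)$ under the two measures $\mu^{\otimes2}$, where
\begin{equation}
\Gamma(q)=e^{-N\beta^2/2}\,\E_O\exp\Big\{\frac{\beta N}2\big[(1+q)M_{11}+(1-q)M_{22}\big]\Big\}.
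\end{equation}
This function is even and convex, hence nondecreasing in $|q|$. Let $\rho=h\ln N$. For $0\le q\le\rho$, Stirling's formula shows that both tails $\mu^{\otimes2}\{|R|>q\}$ equal $2\Phi(-q\sqrt N)[1+O(N^{-1/4})]$. Integrating the tails against $d\Gamma$, we see that the Ising average of $\Gamma(\min(|R|,\rho))$ is at most $(1+CN^{-1/4})L_{\rm S}^2$. Thus
\begin{equation}
\E_O(L_{\rm I}-L_{\rm S})^2\le CN^{-1/4}L_{\rm S}^2+\E_O[L_{\rm I}^2\pi_{\ln N}],
\end{equation}
with $\pi_{\ln N}$ taken in the Ising model. The event $A_{\ln N}$ depends only on the spectrum. By Eq.~(\ref{eq:trunc}), the last term has negligible mean on that event, and the complement has negligible probability. For $0<n<1$ we have $|L_{\rm I}^n-L_{\rm S}^n|\le L_{\rm S}^{n-1}|L_{\rm I}-L_{\rm S}|$. H\"older's inequality and the moment bounds then give $|\E L_{\rm I}^n-\E L_{\rm S}^n|\le CN^{-1/8}\E L_{\rm S}^n$, up to a negligible term. The two functions $\Psi_0$ agree for $0<n<1$, and by analyticity in the whole half-plane.

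For property (iii), take a real $n>2$, a small fixed $q>0$ and $r=qN^{1/3}$. In both models Stirling's formula gives $\mu^{\otimes2}\{|R|\ge q\}\ge\exp[-N(q^2/2+Cq^4)-o(N)]$. Equation (\ref{eq:shift}) then bounds $\E[L^2\pi_r]$ from below, while Eq.~(\ref{eq:trunc}) and H\"older's inequality bound it from above:
\begin{equation}
e^{-CNq^4-o(N)}\le\E[L^2\pi_r]\le CNe^{-cNq^3}+C(\E L^n)^{2/n}e^{-c(1-2/n)Nq^3}.
\end{equation}
The constants do not depend on $q$. For small enough $q$ this forces $\E L^n$ to grow exponentially, so the half-plane in Eq.~(\ref{eq:main}) cannot be moved to the right.

The first correction can be made explicit. Applying Eq.~(\ref{eq:cavity}) to $U$ alone and using Eqs.~(\ref{eq:main}), (\ref{eq:U}) and (\ref{eq:second}), we obtain
\begin{equation}
\omega_0\big[(d+\tau S_2+3S_3+X\!\cdot\!\partial)P\big]=0 .
\label{eq:SD}
\end{equation}
This is the identity that a rescaling of $X$ would produce in an integral with the cubic weight $\exp(\tau S_2/2+S_3)$ of replica theory \cite{PRS}. Now set $P=1$ and let $v$ be the limiting variance of $\ve^2$, which is $2$ on the sphere and $0$ for Ising spins. Put $S_4=\sum_{a<b}X_{ab}^4$ and $\Xi=\sum_a(\sum_{b\ne a}X_{ab}^2)^2$. Let $S_\square$ be the sum of $X_{ab}X_{bc}X_{ce}X_{ea}$ over the distinct cycles on four different replicas. The parity rule gives the following cumulants with respect to $\ve$, at leading order in $h$:
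\begin{equation}
\begin{gathered}
\E_\ve D_4=\tfrac12\tau d,\qquad {\rm cum}(D_1,D_3)=0,\qquad {\rm cum}(D_2,D_2)=\tau^2S_2+\tfrac14v\,\Xi,\\
{\rm cum}(D_1,D_1,D_2)=6\tau S_3-\tfrac12v\,\Xi,\qquad {\rm cum}(D_1,D_1,D_1,D_1)=24B+3v\,\Xi,
\end{gathered}
\end{equation}
where $B=S_\square-\gamma S_4$ and $\gamma=(2+4v-v^2)/24$. The terms in $\Xi$ cancel in the cumulant expansions of both Eq.~(\ref{eq:first}) and Eq.~(\ref{eq:second}). The next coefficient in the former is $\frac12\tau d+\frac12\tau^2S_2+3\tau S_3+B$, and in the latter it is $6\tau S_3+4B$. Hence $T_41=\frac12\tau(d+\tau S_2+2S_3)-\frac13B$. With Eqs.~(\ref{eq:omega1}) and (\ref{eq:SD}),
\begin{equation}
\Psi_1=\omega_0\big(S_\square+\tfrac32\tau S_3-\gamma S_4\big),\qquad
\gamma=\begin{cases}1/4&\text{spherical},\\ 1/12&\text{Ising}.\end{cases}
\label{eq:psi1}
\end{equation}

The replica limit is now an ordinary derivative at an interior point of the domain of analyticity. Since $m_N(1)=1$ at $n=0$, we have $\Psi_0(0,\tau)=1$ and $\Psi_j(0,\tau)=0$ for $j\ge1$. Differentiating Eq.~(\ref{eq:main}) gives, for every $K$,
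\begin{equation}
\E\ln Z=\frac{N\beta^2}4-\frac{\ln N}{12}+\sum_{j=0}^{K-1}f_j(\tau)N^{-j/3}+O(N^{-K/3}),\qquad f_j=\partial_n\Psi_j\big|_{n=0}.
\label{eq:free}
\end{equation}
The scaling function $f_0$ is common to the two models and satisfies $f_0'=-\frac14\lim\E\langle X_{12}^2\rangle$. The sums $S_4$, $S_3$ and $S_\square$ have $\binom n2$, $\binom n3$ and $3\binom n4$ terms, so Eq.~(\ref{eq:psi1}) gives
\begin{equation}
f_1=\lim_{N\to\infty}\E\Big\langle\frac\gamma2X_{12}^4+\frac\tau2X_{12}X_{23}X_{13}-\frac34X_{12}X_{23}X_{34}X_{14}\Big\rangle .
\end{equation}
Two temperature derivatives of Eq.~(\ref{eq:free}) yield a full expansion of the specific heat per site, beginning with
\begin{equation}
C_V=\frac{\beta^2}N\,\partial_\beta^2\,\E\ln Z=\frac12+\Big[\frac\tau2+4f_0''(\tau)\Big]N^{-1/3}+O(N^{-2/3}).
\end{equation}
The first term is the KTJ value at the transition. The second describes the rounding of their cusp in a finite sample, and it is the same for Ising spins. Setting $n=0$ in Eq.~(\ref{eq:main}) likewise expands every overlap moment, including the spin-glass susceptibility $N^{1/3}\E\langle X_{12}^2\rangle$.

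The sample-to-sample fluctuations follow by taking the logarithm of Eq.~(\ref{eq:main}), with $P=1$, in a small disc around $n=0$. The $k$th cumulant of $\ln Z$, for $k\ge2$, is
\begin{equation}
{\rm cum}_k(\ln Z)=\delta_{k2}\,\frac{\ln N}6+\sum_{j=0}^{K-1}c_{kj}(\tau)N^{-j/3}+O(N^{-K/3}),\qquad c_{k0}=\partial_n^k\ln\Psi_0\big|_{n=0}.
\end{equation}
Every cumulant beyond the second thus converges, to the same limit in both models. With $t=\frac16\ln N$ and $W=\ln L+t/2$, Eq.~(\ref{eq:main}) also says that $e^{-tn^2/2}\,\E e^{nW}\to\Psi_0(n,\tau)$ locally uniformly in the half-plane. This is mod-Gaussian convergence, and it contains the central limit theorem. When such a limit has no real zeros, as property (i) guarantees, Theorem 4.2.1 of Ref.~\cite{FMN} gives the sharp tail formula
\begin{equation}
\Prob\{W\ge yt\}=\frac{\Psi_0(y,\tau)}{y\sqrt{2\pi t}}\,N^{-y^2/12}\,[1+o(1)],\qquad 0<y<2 .
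\end{equation}
For every $y<0$ the same formula, with $|y|$ in the denominator, gives $\Prob\{W\le yt\}$.

In summary, the replica calculation at the spin-glass transition can be carried out rigorously, to all orders and with no assumption on the structure of the overlap matrix. Within the critical window this accomplishes two aims of Ref.~\cite{AR}: it goes beyond mean-field theory for the spherical model, and it extends to a model whose low-temperature phase breaks replica symmetry. The extension is possible because the cancellation in Eq.~(\ref{eq:T}) involves only the symmetry and the variance of the added spin. The fourth moment of that spin first appears at relative order $N^{-1/3}$, through the single number $\gamma$.

The series obtained here are asymptotic, and we make no claim about their convergence or about fixed temperatures below the transition. We have also not found $\Psi_0$ in closed form. By property (ii) it is enough to compute it for the spherical model, where the partition function depends only on the eigenvalues of the couplings. Whether it has a Painlev\'e description of the kind suggested by the Coulomb gas of Ref.~\cite{AR} remains open.

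\end{document}
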